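\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[A remainder in the Bogomolov-Gieseker inequality]
{A remainder term in the Bogomolov-Gieseker inequality on compact K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fu and Ou described the equality case of the Bogomolov-Gieseker inequality on compact
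K\"ahler klt varieties. We show what the discriminant controls when it does not vanish.
For a semistable vector bundle on any compact K\"ahler variety, it dominates the
instability of every pullback, with explicit constants which do not depend on the rank.
On compact K\"ahler manifolds, we deduce that all Chern classes and all cohomology groups
are polynomially bounded in terms of the rank, the first Chern class and the discriminant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the theory of semistable vector bundles is governed by one number. Let
$(X,\omega)$ be a compact K\"ahler variety of dimension $n\ge2$. The discriminant of a
vector bundle $\cE$ of rank $r$ on $X$ is
\[
\delta(\cE)=\Big(c_2(\cE)-\frac{r-1}{2r}c_1(\cE)^2\Big)\cdot\omega^{n-2}.
\]
The starting point is the following inequality, which goes back to \cite{Bog78} for
projective surfaces, and to \cite{UY86,BS94} in the K\"ahler case.

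\begin{thm}\label{thm:BG}
If $X$ is smooth and $\cE$ is $\omega$-semistable, then $\delta(\cE)\ge0$.
\end{thm}

On projective varieties, this inequality has two complements. The first describes the
equality case: if $\delta(\cE)=0$, then $\cE$ stays semistable on every curve, see
\cite{FL22} and the references there. The second is quantitative. The discriminant
governs the restriction of $\cE$ to hypersurfaces (\cite{Bog94,Lan04}), and together with
the rank and $c_1$ it bounds the higher Chern classes and the cohomology
(\cite{EF80,Mar81,Lan04}). These quantitative results rely on hyperplane sections.

For K\"ahler varieties, the first complement is now well developed. Ou proved the
orbifold inequality on klt varieties in \cite{Ou24}. Fu and Ou showed in \cite{FO25} that
a stable reflexive sheaf of degree zero with vanishing orbifold Chern numbers becomes
unitary flat on a quasi-\'etale cover; see also \cite{GP26,ZZZ26}. The second complement
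is harder to reach, because $X$ may have no hypersurface at all. The cases in which
boundedness has been established are surveyed in \cite{PT24}.

This paper proves the second complement for vector bundles, by adding a remainder term to
Theorem \ref{thm:BG}. The variety enters only through its volume $V=\omega^n$ and through a
lower bound $\eps>0$ for the Seshadri constant of the diagonal of $X\times X$, defined in
Section \ref{sub:var}. If $\omega$ is very ample, one can take $\eps=1$. We set
\begin{equation}\label{eq:const}
M=\frac{200(n+3)}{\eps^{n-1}},\qquad K=\frac{2(n+1)V}{\eps^{n+1}}.
\end{equation}

\begin{thm}\label{thm:main}
Let $\cE$ be an $\omega$-semistable vector bundle on a compact K\"ahler variety
$(X,\omega)$ with arbitrary singularities. Let $f\colon W\to X$ be a holomorphic map from
a compact K\"ahler manifold, and let $\gamma$ be a product of $\dim W-1$ nef classes on $W$
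such that $d=f^*\omega\cdot\gamma>0$. Consider a filtration of $f^*\cE$ by saturated
subsheaves, whose successive quotients have ranks $r_i$ and $\gamma$-slopes
$\mu_1>\dots>\mu_l$. Put $\lambda_i=(\mu_i-\mu(f^*\cE))/d$. Then
\[
\delta(\cE)\ \ge\ \frac1M\sum_{i=1}^l\frac{r_i\,\lambda_i^2}{K+|\lambda_i|}.
\]
\end{thm}

The main example is the Harder-Narasimhan filtration. No genericity is required of $f$, and
its image may lie in the singular locus. The remainder is quadratic for small slopes and
linear for large ones. Neither exponent can be improved, see Remark \ref{rmk:sharp}.

In the next two statements, $\cE$ is as in Theorem \ref{thm:main}, its rank is $r$, and
\begin{equation}\label{eq:t}
t=M\delta(\cE)+\sqrt{KM\delta(\cE)}.
\end{equation}

\begin{thm}\label{thm:nef}
The following properties hold.
\begin{enumerate}
\item Let $\rho\colon\widetilde X\to X$ be a K\"ahler resolution, and let
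$\pi\colon P\to\widetilde X$ be the bundle of one-dimensional quotients of $\rho^*\cE$.
Then the class
\[
\zeta=c_1(\cO_P(1))+\pi^*\rho^*\Big(t\omega-\frac{c_1(\cE)}r\Big)
\]
is nef.
\item Assume that $X$ is smooth. For every closed real $(1,1)$-form $\alpha\in c_1(\cE)$
and every $t'>t$, there is a Hermitian metric on $\cE$ such that, in the sense of Nakano,
\[
\frac{\sqrt{-1}}{2\pi}\Theta\ \ge\ \Big(\frac\alpha r-(r+1)t'\omega\Big)\otimes\mathrm{Id}.
\]
\end{enumerate}
\end{thm}

We write $\ch^0(\cE)=\ch(\cE)\,e^{-c_1(\cE)/r}$, and we fix a norm on $H^*(X,\RR)$.

\begin{thm}\label{thm:bounds}
The following properties hold for all $k\ge1$ and $i\ge0$.
\begin{enumerate}
\item There is a constant $C_n$, depending only on $n$, such that
\[
|\ch^0_k(\cE)\cdot\omega^{n-k}|\le C_n(rt)^kV.
\]
\item If $X$ is smooth, there is a constant $C$, independent of $\cE$, such that
\[
\|\ch^0_k(\cE)\|\le C(rt)^k,\qquad
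h^i(X,\cE)\le Cr\Big(1+\frac{\|c_1(\cE)\|}{r}+rt\Big)^n.
\]
\end{enumerate}
\end{thm}

In particular, on a compact K\"ahler manifold, the semistable bundles with given rank, given
$c_1$ and bounded discriminant have only finitely many possible Chern classes. Applying the
theorem to $\mathcal{E}nd(\cE)$, we also see that the dimension of the deformation space of
$\cE$ is bounded by a polynomial in $r$ and $\delta(\cE)$.

The proof goes as follows. In place of a hyperplane section, we use the graph of $f$ in
$X\times W$. After blowing it up, a quotient of $f^*\cE$ defines an elementary modification
of the pullback of $\cE$ along the exceptional divisor. The degree of the quotient appears
in the second Chern character of the new bundle. Hence the Bogomolov-Gieseker inequality on
the blowup bounds this degree from below, up to an error proportional to the rank. We remove
the error by applying the estimate to all tensor powers of $\cE$. Nefness then follows from
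the criterion of Demailly and P\u aun, and it bounds the Chern classes. For the cohomology,
we imitate the Koszul argument of Castelnuovo-Mumford regularity, with line bundles which
are only approximately holomorphic.

Several ideas come from earlier work. Applying the inequality to an elementary modification
is Bogomolov's method for restriction theorems \cite{Bog94}. Lemma \ref{lem:change} is a
rank-free form of arguments of Langer \cite{Lan04}, and related inequalities for families
are due to Moriwaki \cite{Mor98}. The probabilistic treatment of filtered tensor powers
follows Faltings and W\"ustholz \cite{FW94}. Approximately holomorphic sections are due to
Donaldson \cite{Don96}; see \cite{BU96} for the spectral gap and \cite{Pop12} for irrational
K\"ahler classes.

Our results have limits. They concern locally free sheaves, so they do not contain the
theorem of \cite{FO25} on reflexive sheaves. They bound numerical invariants, and we do not
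construct bounded families. We also do not obtain the linear inequalities for complexes
which would be needed to construct Bridgeland stability conditions on K\"ahler manifolds.

Section \ref{sec:prelim} collects the known results that we use, and develops a measure of
instability adapted to nef classes. Theorem \ref{thm:main} is proved in Section
\ref{sec:quot}. Theorems \ref{thm:nef} and \ref{thm:bounds} are proved in Section
\ref{sec:bounds}.

\section{Preliminaries}\label{sec:prelim}

\subsection{K\"ahler varieties and semistable bundles}\label{sub:var}
A variety is a reduced and irreducible complex analytic space. We use the same letter for a
K\"ahler form and for its class. A projective modification of a compact K\"ahler variety is
K\"ahler.

By a K\"ahler resolution of $X$ we mean any bimeromorphic morphism
$\rho\colon\widetilde X\to X$ from a compact K\"ahler manifold. A vector bundle $\cE$ on $X$
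is $\omega$-semistable if $\rho^*\cE$ is slope semistable with respect to
$(\rho^*\omega)^{n-1}$. This does not depend on $\rho$. Indeed, any two resolutions are
dominated by a third one, and exceptional divisors have degree zero. If $X$ is normal, this
is the usual notion.

Let $\widehat X\to X\times X$ be the blowup of the diagonal, with exceptional Cartier
divisor $\widehat\Delta$. Since $-\widehat\Delta$ is relatively ample, the class
\begin{equation}\label{eq:eps}
\mathrm{pr}_1^*\omega+\mathrm{pr}_2^*\omega-\eps\widehat\Delta
\end{equation}
is K\"ahler on $\widehat X$ for small $\eps>0$. We fix any $\eps>0$ such that the pullback of
\eqref{eq:eps} to every compact K\"ahler manifold mapping to $\widehat X$ is nef. If $\omega$
is the hyperplane class of a projective embedding, then $\eps=1$ is allowed, because the
diagonal is cut out by the forms $x_iy_j-x_jy_i$.

\subsection{The inequality for multipolarizations}
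We will use the following known facts.

\begin{thm}\label{thm:known}
Let $Y$ be a compact K\"ahler manifold, let $A$ be a K\"ahler class, and let $\Omega$ be a
product of $\dim Y-2$ K\"ahler classes.
\begin{enumerate}
\item Every torsion-free sheaf on $Y$ has a Harder-Narasimhan filtration with respect to
$A\Omega$.
\item If $\cF$ is torsion-free and $A\Omega$-semistable, then
$\big(c_1(\cF)^2-2\rk(\cF)\ch_2(\cF)\big)\cdot\Omega\ge0$.
\item The quadratic form $\xi\mapsto\xi^2\Omega$ on $H^{1,1}(Y,\RR)$ is nondegenerate, with
exactly one positive eigenvalue.
\end{enumerate}
\end{thm}

The class $A\Omega$ is represented by a power of a balanced metric, so (1) follows from
\cite{Bru01}. For (2), see \cite{CW21} for stable bundles, and \cite[Proposition
5.1]{Che22} or \cite[Theorem 3.2]{ZZZ26} for semistable reflexive sheaves. The torsion-free
case follows, since passing to the double dual does not increase the left-hand side. Item (3)
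is proved in \cite{DN06}.

\subsection{Instability with respect to nef classes}\label{sub:inst}
Let $Y$ be a compact K\"ahler manifold with a K\"ahler class $\theta$, and fix
$\kappa\in H^{1,1}(Y,\RR)$. For a coherent sheaf $\cF$, we denote by $c(\cF)$ and $s(\cF)$
the components of $\ch(\cF)e^{-\kappa}$ in $H^2$ and $H^4$. Both are additive, and the class
in Theorem \ref{thm:known}(2) equals $c(\cF)^2-2\rk(\cF)s(\cF)$.

Let $\gamma$ be a product of $\dim Y-1$ nef classes, and let $\cG$ be a vector bundle. We
define
\[
I_\gamma(\cG)=\sup\sum_i t_i\,c(\cG_i)\cdot\gamma .
\]
The supremum is taken over all filtrations $0=\cF_0\subset\dots\subset\cF_l=\cG$ by saturated
subsheaves, with quotients $\cG_i=\cF_i/\cF_{i-1}$ of ranks $r_i$, and over all real numbers
$t_1\ge\dots\ge t_l$ with $\sum r_it_i^2\le1$.

\begin{lemma}\label{lem:inst}
The following properties hold.
\begin{enumerate}
\item The number $I_\gamma(\cG)$ is finite. It vanishes if $c(\cG)\cdot\gamma=0$ and
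$c(\cF)\cdot\gamma\le0$ for all saturated subsheaves $\cF\subset\cG$.
\item Let $\gamma_\tau$ be obtained by adding $\tau\theta$ to each factor of $\gamma$. Then
$I_{\gamma_\tau}(\cG)\to I_\gamma(\cG)$ as $\tau\to0^+$. The same is true for the maximal
slope of $\cG$.
\item Assume that the factors of $\gamma$ are K\"ahler. Let $\cG_i$ be the Harder-Narasimhan
factors of $\cG$, and put $x_i=c(\cG_i)\cdot\gamma/r_i$. Then
$I_\gamma(\cG)^2=\sum r_ix_i^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subsheaf $\cF$ of rank $k$ gives a nonzero map $\det\cF\to\bigwedge^k\cG$. By pulling back a
Hermitian metric, we see that $C\theta-c_1(\cF)$ is pseudoeffective, for some $C$ independent
of $\cF$. Hence $c(\cF)\cdot\gamma$ is bounded from above. Now (1) follows from the identity
\begin{equation}\label{eq:abel}
\sum_it_i\,c(\cG_i)=\sum_{i<l}(t_i-t_{i+1})\,c(\cF_i)+t_l\,c(\cG).
\end{equation}

For (2), the difference $\gamma_\tau-\gamma$ is a finite sum of products of nef classes, with
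positive coefficients of size $O(\tau)$. By (1), we get $I_{\gamma_\tau}\le I_\gamma+O(\tau)$.
On the other hand, a supremum of continuous functions of $\tau$ is lower semicontinuous. The
same two arguments apply to the maximal slope.

For (3), we regard $(t_i)$ and $(x_i)$ as decreasing step functions $t$ and $x$ on
$[0,\rk\cG]$. The polygon of any filtration lies below the Harder-Narasimhan polygon. By
\eqref{eq:abel}, the sum defining $I_\gamma$ is therefore at most $\int tx\le\|x\|_{L^2}$. This
bound is attained by the Harder-Narasimhan filtration, with $t$ proportional to $x$.
\end{proof}

\begin{lemma}\label{lem:tensor}
If $\cE$ is $\omega$-semistable of rank $r$ on $X$, then $\cE^{\otimes k}$ is
$\omega$-semistable, and $\delta(\cE^{\otimes k})=kr^{k-1}\delta(\cE)$.
\end{lemma}

\begin{proof}
We work on a K\"ahler resolution. With respect to a K\"ahler class, the reflexive tensor
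product of semistable sheaves is semistable, by \cite{BS94}. Hence
$\mu_{\max}(\cE^{\otimes k})\le k\mu_{\max}(\cE)$ for the class $\rho^*\omega+\tau\theta$. We
let $\tau\to0$ and apply Lemma \ref{lem:inst}(2). The formula holds because $\ch^0$ is
multiplicative, $\ch^0_1=0$ and $\delta=-\ch_2^0\cdot\omega^{n-2}$.
\end{proof}

\begin{lemma}\label{lem:change}
Let $A,B$ be nef classes on $Y$, and let $\Omega$ be a product of $\dim Y-2$ nef classes. Put
$a=A^2\Omega$, $b=B^2\Omega$ and $e=AB\Omega$. For every vector bundle $\cG$, we have
\begin{align}
2a\,s(\cG)\Omega&\le I_{A\Omega}(\cG)^2,\label{eq:ch1}\\
a\,I_{B\Omega}(\cG)^2&\le 2e\,I_{A\Omega}(\cG)I_{B\Omega}(\cG)-2(e^2-ab)\,s(\cG)\Omega.
\label{eq:ch2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:inst}(2), we may assume that $A$, $B$ and the factors of $\Omega$ are
K\"ahler. Let $\cG_i$ be the Harder-Narasimhan factors for one of the classes $A\Omega$ and
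$B\Omega$. We put $\xi_i=c(\cG_i)/r_i$, $y_i=\xi_iA\Omega$ and $x_i=\xi_iB\Omega$. In both
cases, Theorem \ref{thm:known}(2) gives
\begin{equation}\label{eq:sum}
2s(\cG)\Omega\le\sum r_i\,\xi_i^2\Omega .
\end{equation}
By Theorem \ref{thm:known}(3), we have $a\,\xi_i^2\Omega\le y_i^2$. With the filtration for
$A\Omega$, this proves \eqref{eq:ch1}.

Now take the filtration for $B\Omega$. By Theorem \ref{thm:known}(3), we have $e^2\ge ab$, and
the Gram determinant of $(\xi_i,A,B)$ is nonnegative. Expanding this determinant, we obtain
\[
(e^2-ab)\,\xi_i^2\Omega\le2e\,x_iy_i-a\,x_i^2-b\,y_i^2\le2e\,x_iy_i-a\,x_i^2.
\]
We have $\sum r_ix_i^2=I_{B\Omega}(\cG)^2$. Since the $x_i$ are decreasing, they can be used
as weights in the definition of $I_{A\Omega}$, after normalization. Thus
$\sum r_ix_iy_i\le I_{B\Omega}(\cG)I_{A\Omega}(\cG)$. Together with \eqref{eq:sum}, this
proves \eqref{eq:ch2}.
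\end{proof}

\begin{lemma}\label{lem:modif}
Let $D$ be an effective divisor on $Y$. Let $\cG(-D)\subset\cG'\subset\cG$ be vector bundles
with $c_1(\cG')=c_1(\cG)-qD$. Then
\[
I_\gamma(\cG')\le I_\gamma(\cG)+\sqrt q\;D\cdot\gamma .
\]
\end{lemma}

\begin{proof}
A filtration of $\cG'$ induces a filtration of $\cG$ by saturation, and the quotients satisfy
$\cG_i(-D)\subset\cG'_i\subset\cG_i$. Hence the numbers
$b_i=(c(\cG_i)-c(\cG'_i))\cdot\gamma$ satisfy $0\le b_i\le r_i\,D\cdot\gamma$ and
$\sum b_i=q\,D\cdot\gamma$. If $\sum r_it_i^2\le1$, then
\[
\Big|\sum t_ib_i\Big|\le\Big(\sum b_i^2/r_i\Big)^{1/2}\le\sqrt q\;D\cdot\gamma .
\]
The lemma follows.
\end{proof}

\section{Uniform estimates on quotient bundles}\label{sec:quot}

Throughout this section, $X$, $\cE$, $f\colon W\to X$, $\gamma$ and $d$ are as in Theorem
\ref{thm:main}.

\subsection{The blowup along the graph}
Let $\Gamma\subset X\times W$ be the graph of $f$, and let $Y$ be a K\"ahler resolution of the
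blowup of $X\times W$ along $\Gamma$. We denote by $p\colon Y\to X$ and $g\colon Y\to W$ the
projections. The scheme-theoretic preimage $D$ of $\Gamma$ is an effective divisor, possibly
reducible and non-reduced, and
\begin{equation}\label{eq:D}
p|_D=(f\circ g)|_D
\end{equation}
as morphisms of complex spaces. We set
\[
\omega_1=p^*\omega,\quad \omega_2=g^*f^*\omega,\quad A=\omega_1+\omega_2,\quad
B=A-\eps D,\quad \Xi=g^*\gamma .
\]
The ideal of $\Gamma$ is the pullback of the ideal of the diagonal. Hence $Y$ maps to
$\widehat X$, and $B$ is the pullback of \eqref{eq:eps}. In particular, $A$ and $B$ are nef.

For general $y\in W$, the fiber $Y_y=g^{-1}(y)$ is a K\"ahler resolution of $X$. For general
$x\in X$, the fiber $Y_x=p^{-1}(x)$ is a K\"ahler resolution of $W$. We have
\begin{equation}\label{eq:fibers}
\omega_1^n=V[Y_x],\qquad g^*\alpha\cdot\Xi=(\alpha\cdot\gamma)[Y_y]\quad
\text{for }\alpha\in H^2(W,\RR).
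\end{equation}

\begin{lemma}\label{lem:numbers}
Put $a=(n+1)Vd$ and $m=DB^{n-1}[Y_y]$. The following properties hold.
\begin{enumerate}
\item The classes $DA^2\,\Xi$ and $D\,p^*\beta\;\Xi$ vanish, for every $\beta\in H^4(X,\RR)$.
\item We have $\eps^{n-1}\le m\le V/\eps$ and $DAB^{n-1}\Xi=2dm$.
\item We have $A^3B^{n-2}\Xi=A^2B^{n-1}\Xi=a$ and $AB^n\Xi=a-2\eps dm$.
\item We have $D^2B^{n-1}\Xi\ge-a/\eps^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:D}, we have $DA=2D\omega_2$ and $D\,p^*\beta=D\,g^*f^*\beta$. Since
$H^4(W)\cdot\gamma=0$, we obtain (1).

On $Y_y$, the divisor $D$ is defined by the pullback of the maximal ideal of the point $f(y)$.
Therefore $(-1)^{n-1}D^n[Y_y]$ is the multiplicity of $X$ at $f(y)$, which is at least $1$.
The classes $\omega_2$ and $D\omega_1$ vanish on $Y_y$. It follows that $m\ge\eps^{n-1}$ and
that $0\le B^n[Y_y]=V-\eps m$. The last formula of (2) follows from $DA=2D\omega_2$ and
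\eqref{eq:fibers}.

Since $\omega_1^{n+1}=0$ and $\omega_2^2\,\Xi=0$, we have $A^{n+1}\Xi=a$. By (1), we may
replace $B$ by $A$ in any product which contains $A^2\Xi$. Moreover,
$AB^n\Xi=A^2B^{n-1}\Xi-\eps DAB^{n-1}\Xi$. This proves (3).

Finally, $0\le B^{n+1}\Xi=AB^n\Xi-\eps DB^n\Xi$, so that $\eps DB^n\Xi\le a$. As
$\eps D^2=DA-DB$ and $DAB^{n-1}\Xi\ge0$, we obtain (4).
\end{proof}

\subsection{A linear estimate}

\begin{prop}\label{prop:linear}
Let $\cQ$ be a locally free quotient of $f^*\cE$ of rank $q>0$, and put
$\lambda=(\mu(\cQ)-\mu(f^*\cE))/d$. Then
\[
-q\lambda\le\frac{M}{200}\,\delta(\cE)+\frac K2\,q .
\]
\end{prop}

\begin{proof}
We use the notation of Section \ref{sub:inst} on $Y$, with $\kappa=p^*c_1(\cE)/r$. Let
$\cG=p^*\cE$, so that $c(\cG)=0$ and $s(\cG)=p^*\ch_2^0(\cE)$. We put
$S=(n-1)\,d\,\delta(\cE)$. By Lemma \ref{lem:numbers}(1) and \eqref{eq:fibers},
\begin{equation}\label{eq:S}
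s(\cG)B^{n-1}\Xi=s(\cG)AB^{n-2}\Xi=s(\cG)A^{n-1}\Xi=-S .
\end{equation}

\medskip
\textit{Step 1.} We show that $I_{A^n\Xi}(\cG)=0$. By \eqref{eq:fibers},
\[
A^n\Xi=V\,[Y_x]\,\Xi+nd\;\omega_1^{n-1}[Y_y].
\]
Let $\cF\subset\cG$ be saturated. It is a subbundle outside a subset of codimension at least
two. So it induces a subsheaf of $\cG$ on the general fibers $Y_x$ and $Y_y$, whose first
Chern class is the restriction of $c_1(\cF)$. On $Y_x$, the bundle $\cG$ is trivial and
$\kappa=0$. Hence $-c(\cF)$ is effective there, and $c(\cF)[Y_x]\Xi\le0$. On $Y_y$, the
semistability of $\cE$ gives $c(\cF)\,\omega_1^{n-1}[Y_y]\le0$. We conclude by Lemma
\ref{lem:inst}(1).

\medskip
\textit{Step 2.} We bound $I:=I_{AB^{n-1}\Xi}(\cG)$. We apply \eqref{eq:ch2} with
$\Omega=AB^{n-2}\Xi$. By Lemma \ref{lem:numbers}, we have $A\Omega=A^n\Xi$ and
\[
A^2\Omega=AB\Omega=a,\qquad B^2\Omega=a-2\eps dm .
\]
Step 1 and \eqref{eq:S} then give
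\begin{equation}\label{eq:I}
I^2\le4\eps dm\,S .
\end{equation}
In particular, $S\ge0$.

\medskip
\textit{Step 3.} We modify $\cG$ along $D$. By \eqref{eq:D}, there is a surjection
$\cG\to\cG|_D\to(g^*\cQ)|_D$. Its kernel $\cG'$ is locally free, it contains $\cG(-D)$, and
\[
\ch(\cG')=\ch(\cG)-\ch(g^*\cQ)(1-e^{-D}).
\]
It follows that $c(\cG')=-qD$ and $s(\cG')=s(\cG)-c(g^*\cQ)D+\frac q2D^2$. By \eqref{eq:D}
and \eqref{eq:fibers}, we have $c(g^*\cQ)DB^{n-1}\Xi=mq\lambda d$. We put
$\Omega'=B^{n-1}\Xi$. Then \eqref{eq:S} and Lemma \ref{lem:numbers}(4) yield
\begin{equation}\label{eq:lower}
s(\cG')\Omega'\ge-S-mq\lambda d-\frac{qa}{2\eps^2}.
\end{equation}

\medskip
\textit{Step 4.} We bound the same number from above. By Lemma \ref{lem:modif} and Lemma
\ref{lem:numbers}(2), we have $I_{A\Omega'}(\cG')\le I+2\sqrt q\,dm$. Since $A^2\Omega'=a$,
the inequalities \eqref{eq:ch1} and \eqref{eq:I} give
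\[
s(\cG')\Omega'\le\frac{I^2+4qd^2m^2}{a}\le\frac{4S}{n+1}+\frac{4qdm}{(n+1)\eps}.
\]
Here we used $\eps dm/a\le1/(n+1)$, which follows from $\eps m\le V$. We compare with
\eqref{eq:lower} and divide by $md$. The result is
\[
-q\lambda\le\frac{(n-1)(n+5)}{(n+1)\,m}\,\delta(\cE)
+q\Big(\frac{(n+1)V}{2\eps^2m}+\frac4{(n+1)\eps}\Big).
\]
Since $m\ge\eps^{n-1}$, the coefficient of $\delta(\cE)$ is at most
$(n+3)/\eps^{n-1}=M/200$. Since moreover $V\ge\eps^n$ and $n\ge2$, each of the two terms in
the parentheses is at most $K/4$. This proves the proposition.
\end{proof}

\subsection{Tensor powers and the remainder term}
The error $Kq/2$ has the same size, relative to the rank, for all tensor powers of $\cE$. The
next lemma, a consequence of the Marcinkiewicz-Zygmund inequality, takes advantage of this.

\begin{lemma}\label{lem:prob}
Let $\Lambda$ be a real random variable with finitely many values and mean zero. Let $S_k$ be
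the sum of $k$ independent copies of $\Lambda$. Assume that $\EE|S_k|\le uk+K$ for all
$k\ge1$, where $u\ge0$. Then
\[
\EE\Big(\frac{\Lambda^2}{K+|\Lambda|}\Big)\le100\,u .
\]
\end{lemma}

\begin{proof}
By scaling, we may assume that $K=1$. By a limiting argument, we may assume that $u>0$. If
$u\ge1$, the left-hand side is at most $\EE|\Lambda|\le2u$.

Suppose that $u<1$, and let $k=\lfloor1/u\rfloor$. Then $k\ge1/(2u)$ and $\EE|S_k|\le2$. Let
$\Lambda_1,\dots,\Lambda_k$ be the independent copies, and put $R=(\sum\Lambda_i^2)^{1/2}$. By
Jensen's inequality, every partial sum has expected absolute value at most $2$. Hence
$\EE|\sum\pm\Lambda_i|\le4$ for every choice of signs. Averaging over the signs, Khintchine's
inequality gives $\EE R\le4\sqrt3<7$.

Put $R'=(\sum_{i\ge2}\Lambda_i^2)^{1/2}$. This variable is independent of $\Lambda_1$, and we
have $R\le|\Lambda_1|+R'$ and $\EE R'\le7$. We write $R=\sum\Lambda_i^2/R$, with the convention
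$0/0=0$. By Jensen's inequality in the variable $R'$,
\[
7\ge\EE R\ge k\,\EE\Big(\frac{\Lambda_1^2}{|\Lambda_1|+R'}\Big)
\ge k\,\EE\Big(\frac{\Lambda^2}{|\Lambda|+7}\Big)
\ge\frac k7\,\EE\Big(\frac{\Lambda^2}{|\Lambda|+1}\Big).
\]
The last expectation is therefore at most $49/k\le98u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:linear} and its proof show that $\delta(\cE)\ge0$, so we may assume
that $l\ge2$. The filtration $(\cF_i)$ defines a meromorphic section of a flag bundle over
$W$, holomorphic outside a subset of codimension at least two. We resolve it and pull back
$\gamma$. This changes neither $d$ nor the slopes, because exceptional divisors have degree
zero. So we may assume that the $\cF_i$ are subbundles.

Let $\Lambda$ take the value $\lambda_i$ with probability $r_i/r$. Its mean is zero. Fix
$k\ge1$. In $f^*\cE^{\otimes k}$, consider the sum of the subbundles
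$\cF_{i_1}\otimes\dots\otimes\cF_{i_k}$ for which $\lambda_{i_1}+\dots+\lambda_{i_k}\ge0$.
This is a subbundle. Since the $\lambda_i$ are decreasing, the quotient $\cQ$ is filtered by
the products $\bigotimes_j\cF_{i_j}/\cF_{i_j-1}$ with
$\lambda_{i_1}+\dots+\lambda_{i_k}<0$. Hence its invariants $q$ and $\lambda$ satisfy
$q\le r^k$ and
\[
-q\lambda=r^k\,\EE\max(-S_k,0)=\frac{r^k}2\,\EE|S_k| .
\]
By Lemma \ref{lem:tensor}, Proposition \ref{prop:linear} applies to $\cE^{\otimes k}$. It
gives
\[
\EE|S_k|\le\frac{M\delta(\cE)}{100\,r}\,k+K .
\]
Lemma \ref{lem:prob} now shows that $\sum r_i\lambda_i^2/(K+|\lambda_i|)\le M\delta(\cE)$.
\end{proof}

\begin{remark}\label{rmk:sharp}
Both exponents in the remainder are optimal.

Let $Z$ be a set of $k$ points on a line $\ell\subset\mathbb P^2$. The Serre construction gives
a bundle $0\to\cO\to\cE\to\mathcal I_Z\to0$. It is semistable, $\delta(\cE)=k$, and $\cE|_\ell$
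has $\cO_\ell(-k)$ as a quotient. So the remainder cannot grow faster than linearly.

Next, let $U$ be a stable bundle of rank $k$ and degree $1$ on an elliptic curve $T$. On
$T\times T$ with the product principal polarization, the bundle
$\cE=(U\boxtimes U^*)\oplus(U^*\boxtimes U)$ is semistable of rank $2k^2$, and
$\delta(\cE)=2$. On a factor, its slopes are $\pm1/k$. So $\lambda_i^2$ cannot be replaced by a
smaller power of $|\lambda_i|$ near zero.
\end{remark}

\section{Uniform estimates on Chern classes and cohomology}\label{sec:bounds}

\subsection{Nefness and Nakano positivity}
In Theorem \ref{thm:main}, each $\lambda_i$ satisfies
$\lambda_i^2\le M\delta(\cE)(K+|\lambda_i|)$. By the definition \eqref{eq:t}, we get
\begin{equation}\label{eq:lambda}
|\lambda_i|\le t .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
Let $Z\subset P$ be a subvariety of dimension $w\ge1$, and let $\gamma$ be a product of $w-1$
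K\"ahler classes on $P$. We claim that
\begin{equation}\label{eq:claim}
\zeta\cdot\gamma\cdot Z\ge0 .
\end{equation}
Let $W$ be a K\"ahler resolution of $Z$, and let $f\colon W\to X$ be the induced map. The
pullback $\cQ$ of $\cO_P(1)$ is a quotient of $f^*\cE$. If $f$ is constant, then $\cQ$ is
globally generated, and the claim is clear. Otherwise $d=f^*\omega\cdot\gamma>0$, and the
left-hand side of \eqref{eq:claim} equals $(\lambda+t)d$, with $\lambda$ as in Proposition
\ref{prop:linear}. If $\lambda<0$, the two-step filtration defined by $\cQ$ has decreasing
slopes, so $\lambda\ge-t$ by \eqref{eq:lambda}. This proves the claim.

Fix a K\"ahler class $\theta$ on $P$, and put $H_\tau=\zeta+\tau\theta$. Let $\tau_0$ be the
infimum of the $\tau>0$ for which $H_\tau$ is K\"ahler. Suppose that $\tau_0>0$. For
$\tau>\tau_0$ and $0\le j<w$, the claim gives
\[
H_\tau^{j+1}\theta^{w-1-j}\cdot Z\ge\tau\,H_\tau^j\theta^{w-j}\cdot Z .
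\]
Hence $H_\tau^w\cdot Z\ge\tau^w\theta^w\cdot Z$. In the limit, the nef class $H_{\tau_0}$ has
positive top intersection number on every subvariety. By \cite[Theorem 0.1]{DP04}, it is
K\"ahler. This contradicts the openness of the K\"ahler cone, and proves (1).

For (2), we take $\widetilde X=X$. The class $\zeta$ is nef and relatively K\"ahler, so
$\zeta+(t'-t)\pi^*\omega$ is K\"ahler. Thus $\cO_P(1)$ has a metric $h$ whose Chern form
satisfies $c_1(h)+\pi^*(t'\omega-\alpha/r)>0$. It induces an $L^2$ metric on
\[
\pi_*\big(K_{P/X}\otimes\cO_P(r+1)\big)=\cE\otimes\det\cE .
\]
Locally on $X$, write $t'\omega-\alpha/r=\frac{\sqrt{-1}}{2\pi}\partial\db\varphi$. The metric
$he^{-\varphi}$ is positively curved, and the corresponding $L^2$ metric is the previous one
multiplied by $e^{-(r+1)\varphi}$. By \cite[Theorem 1.2]{Ber09}, it is Nakano semipositive. So
the curvature of $\cE\otimes\det\cE$ is at least $(r+1)(\alpha/r-t'\omega)$ in the sense of
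Nakano. It remains to tensor with the dual of a metric on $\det\cE$ with Chern form $\alpha$.
\end{proof}

\subsection{Cohomology bounds from a curvature bound}
In this subsection $X$ is smooth. The letter $C$ denotes constants which depend only on
$(X,\omega)$ and on the chosen norm. Our goal is the following substitute for
Castelnuovo-Mumford regularity.

\begin{prop}\label{prop:coh}
Let $\cE$ be a Hermitian holomorphic vector bundle on $X$. Assume that
$\frac{\sqrt{-1}}{2\pi}\Theta\ge-T\omega\otimes\mathrm{Id}$ in the sense of Nakano, with
$T\ge0$. Then, for all $i$,
\[
h^i(X,\cE)\le C\sum_{j=0}^n\|\ch_j(\cE)\|\,(1+T)^{n-j}.
\]
\end{prop}

For each real $k\ge1$, we choose an integral class $\ell_k$ at bounded distance from
$k\omega$. Let $L=L_k$ be a smooth Hermitian line bundle with a unitary connection $\nabla$,
whose Chern form is the harmonic representative $k\omega+\beta_k$ of $\ell_k$. From now on,
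all norms of sections and forms are taken with respect to the metric $k\omega$. Then
$|\beta_k|\le C/k$. We write $\db=\nabla^{0,1}$, also on tensor products with $\cE$. On forms
with values in $\cE\otimes L^j$, where $0\le j\le n+2$, the operator $\db^2$ has order zero
and
\begin{equation}\label{eq:db2}
\|\db^2\|\le C/k .
\end{equation}

\begin{lemma}\label{lem:sections}
There is a constant $C_0$ with the following property. For each integer $\nu\ge1$, there are
$N_\nu$ and $k_\nu$ such that, for all $k\ge k_\nu$, the bundle $L_k^{\oplus N_\nu}$ has a
smooth section $\psi$ with
\[
C_0^{-1}\le|\psi|\le C_0,\qquad|\nabla\psi|\le C_0,\qquad|\db\psi|\le1/\nu .
\]
\end{lemma}

\begin{proof}
We follow \cite{Don96}. Let $d_k$ be the distance for $k\omega$. Around each $x\in X$, we take
rescaled holomorphic coordinates $z$ in which $k\omega$ is standard at $x$, and we trivialize
$L_k$ by parallel transport along rays. As $k\to\infty$, the metric tends to the standard one,
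and the connection form tends to $\frac\pi2\sum(z_ad\bar z_a-\bar z_adz_a)$. The convergence is
uniform in $x$ and on each fixed ball. For the limit connection, the function
$e^{-\pi|z|^2/2}$ is holomorphic.

Let $R\ge3$. We multiply this function by a cutoff with bounded gradient, equal to $1$ for
$|z|\le R-1$ and to $0$ for $|z|\ge R$. For $k$ large in terms of $R$, we obtain sections
$\psi_x$ of $L_k$ such that $|\psi_x|\ge C^{-1}$ on the unit ball around $x$, and
\[
|\psi_x|+|\nabla\psi_x|\le Ce^{-d_k(x,\cdot)^2},\qquad
|\db\psi_x|\le\eta_R\,e^{-d_k(x,\cdot)^2}.
\]
Here $C$ does not depend on $R$, and $\eta_R\to0$ as $R\to\infty$.

Let $\{x_a\}$ be a maximal $1$-separated subset of $(X,d_k)$. The metrics $k\omega$ have
uniformly bounded geometry. Hence $\sum_ae^{-d_k(x_a,\cdot)^2}\le C$, and the support of each
$\psi_{x_a}$ meets fewer than $N$ of the others, where $N$ depends only on $R$. So we can
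divide the $\psi_{x_a}$ into $N$ groups, in each of which the supports are disjoint. Let $\psi$
be the section of $L_k^{\oplus N}$ whose components are the sums over these groups. Then
$|\psi|^2=\sum_a|\psi_{x_a}|^2$, and similarly for $\nabla\psi$ and $\db\psi$. It suffices to
take $R$ large in terms of $\nu$.
\end{proof}

We denote by $\Omega^{0,p}(\cdot)$ the space of smooth $(0,p)$-forms, with its $L^2$ norm.

\begin{lemma}\label{lem:gap}
There is a constant $k_0$, depending only on $(X,\omega)$, such that the following properties
hold for $\cE$ as in Proposition \ref{prop:coh}, for $k\ge k_0(1+T)$ and for $1\le j\le n+1$.
\begin{enumerate}
\item For $p\ge1$, there is a linear map
$G\colon\Omega^{0,p}(\cE\otimes L^j)\to\Omega^{0,p-1}(\cE\otimes L^j)$ such that
$\|Gu\|\le\|u\|$, and such that $e=u-\db Gu$ satisfies
\[
\|\db e\|\le\|\db u\|+Ck^{-1}\|u\|,\qquad\|e\|^2\le\|u\|\,\|\db e\| .
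\]
\item There is a linear map $\Pi$ from $\Omega^{0,0}(\cE\otimes L^j)$ to a vector space of
dimension
\[
\chi_j=\int_X\ch(\cE)\,e^{j\ell_k}\operatorname{Td}(X)
\]
such that $\|v\|^2\le2\|\db v\|^2$ whenever $\Pi v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Box=\db\db^*+\db^*\db$. The K\"ahler identities hold for every unitary connection. Hence
so does the Bochner-Kodaira-Nakano formula, with the $(1,1)$-part of the curvature. We regard
our forms as $(n,p)$-forms with values in $\cE\otimes L^j\otimes K_X^{-1}$. The $(1,1)$-part of
the normalized curvature of this bundle is at least $(j-(T+C)/k)\,k\omega$ in the sense of
Nakano. If $k_0$ is large, it follows that $\Box\ge1$ in degrees $p\ge1$.

For (1), put $z=\Box^{-1}u$ and $Gu=\db^*z$. Then
$\|\db z\|^2+\|\db^*z\|^2=\langle u,z\rangle\le\|u\|^2$. We have $\db e=\db u-\db^2Gu$, which
gives the first estimate on $e$ by \eqref{eq:db2}. We also have $e=\db^*\db z$, so that
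$\|e\|^2=\langle\db z,\db e\rangle\le\|u\|\|\db e\|$.

For (2), let $\mathcal D=\db+\db^*$. By \eqref{eq:db2}, after increasing $k_0$, we have
$\mathcal D^2\ge1/2$ on forms of odd degree. By the index theorem, the kernel of $\mathcal D$
on forms of even degree has dimension $\chi_j$. The nonzero eigenvalues of $\mathcal D^2$ are
the same in even and in odd degrees, so they are at least $1/2$. We take for $\Pi$ the
orthogonal projection onto this kernel, and we note that $\mathcal Dv=\db v$ for a section $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coh}]
We may assume that $k_\nu\ge\max(k_0,\nu)$. We will show that there is some $\nu$ such that, for
all $(\cE,T)$ and all $0\le i\le n$,
\begin{equation}\label{eq:goal}
h^i(X,\cE)\le\binom{N_\nu}{i+1}\chi_{i+1},\qquad\text{where }k=k_\nu(1+T).
\end{equation}
Since $\|\ell_k\|\le Ck$, this implies the proposition. Suppose that \eqref{eq:goal} fails for
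every $\nu$. Passing to a subsequence, we get counterexamples $(\cE_\nu,T_\nu)$ with the same
$i$. We omit the index $\nu$ from the notation.

\medskip
\textit{Step 1.} We construct a double complex. Let $\psi$ be as in Lemma \ref{lem:sections},
and put $\cK^j=\cE\otimes\bigwedge^j(L^{\oplus N})$. This is a direct sum of $\binom Nj$ copies
of $\cE\otimes L^j$. Let $\Psi\colon\cK^j\to\cK^{j+1}$ be the wedge product with $\psi$, and
let $\Psi'\colon\cK^{j+1}\to\cK^j$ be its adjoint divided by $|\psi|^2$. Then
\[
\Psi^2=0,\qquad\Psi\Psi'+\Psi'\Psi=\mathrm{Id}.
\]
The norm of the wedge product with a vector is at most the norm of that vector, whatever $N$
is. Therefore $\Psi$, $\Psi'$ and their covariant derivatives are bounded independently of
$\nu$, and $\|[\db,\Psi]\|\to0$ as $\nu\to\infty$.

For $0\le j\le n+2$, let $\cC^{p,j}$ be the space of sequences
$u=(u_\nu)$, with $u_\nu\in\Omega^{0,p}(\cK^j)$ and $\|u_\nu\|+\|\db u_\nu\|$ bounded, modulo
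the sequences for which this quantity tends to zero. By \eqref{eq:db2}, the operators $\db$,
$\Psi$ and $\Psi'$ act on these spaces, and $\db^2=0$ there. Moreover, $\db$ commutes with
$\Psi$. Indeed, $[\db,\Psi]u$ tends to zero, and so does
\[
\db[\db,\Psi]u=\db^2\Psi u-\Psi\db^2u-[\db,\Psi]\db u .
\]
Thanks to $\Psi'$, the complexes $(\cC^{p,\bullet},\Psi)$ are exact in degrees $0\le j\le n+1$.
By Lemma \ref{lem:gap}(1), if $u\in\cC^{p,j}$ is $\db$-closed, with $p\ge1$ and
$1\le j\le n+1$, then $u=\db Gu$ in $\cC^{p,j}$.

\medskip
\textit{Step 2.} We move a harmonic form to degree zero. For each $\nu$ and each harmonic form
$u^0\in\Omega^{0,i}(\cE)$, we define
\[
u^j=G\Psi u^{j-1}\in\Omega^{0,i-j}(\cK^j)\quad(1\le j\le i),\qquad
v=\Psi u^i\in\Omega^{0,0}(\cK^{i+1}).
\]
The map $u^0\mapsto\Pi v$ is linear. As \eqref{eq:goal} fails, its kernel contains a form $u^0$
of norm $1$. We choose one for each $\nu$. By induction on $j$, the element $\Psi u^{j-1}$ of
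$\cC^{i-j+1,j}$ is $\db$-closed, and $\db u^j=\Psi u^{j-1}$. The same induction shows that
$\db v=0$ in $\cC^{1,i+1}$. By Lemma \ref{lem:gap}(2), we deduce that $v=0$ in $\cC^{0,i+1}$.

\medskip
\textit{Step 3.} We go back to degree $i$. By descending induction on $j$, we find
$w^j\in\cC^{i-j-1,j}$ such that $\Psi(u^j-\db w^j)=0$. For $j=i$, we take $w^i=0$. Given $w^j$
with $j\ge1$, exactness provides $w^{j-1}$ with $u^j-\db w^j=\Psi w^{j-1}$. Then
\[
\Psi u^{j-1}=\db u^j=\Psi\db w^{j-1},
\]
as required. For $j=0$, the map $\Psi$ is injective, so $u^0=\db w^0$ in $\cC^{i,0}$. This means
that $\|u^0-\db w^0\|\to0$. But $u^0$ is harmonic of norm $1$, and hence
$\|u^0-\db w^0\|\ge1$. This contradiction proves \eqref{eq:goal}.
\end{proof}

\subsection{Polynomial bounds}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
We keep the notation of Theorem \ref{thm:nef}, and we omit pullbacks. The classes
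$\sigma_k=\pi_*\zeta^{r-1+k}$ are the complete symmetric functions of the Chern roots of $\cE$,
each root being shifted by $t\omega-c_1(\cE)/r$. In particular, $\sigma_0=1$ and
$\sigma_1=rt\omega$. We first show that, if $k=k_1+\dots+k_l\le n$, then
\begin{equation}\label{eq:segre}
0\le\sigma_{k_1}\cdots\sigma_{k_l}\cdot\omega^{n-k}\le(rt)^kV .
\end{equation}
By continuity, it is enough to prove this with $t$ replaced by any $t'>t$. Consider the numbers
\[
a_j=\sigma_j\,\sigma_{k_2}\cdots\sigma_{k_l}\cdot\omega^{n-k+k_1-j},\qquad0\le j\le k_1 .
\]
They are intersection numbers of nef classes on the $l$-fold fiber product of $P$ over
$\widetilde X$. They are positive, since both $\zeta-(t'-t)\omega$ and $\omega$ are nef. By
Theorem \ref{thm:known}(3) and a passage to the limit, we have $a_j^2\ge a_{j-1}a_{j+1}$. Since
$a_1=rt'a_0$, it follows that $a_{k_1}\le(rt')^{k_1}a_0$. We obtain \eqref{eq:segre} by
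induction on $l$.

By Newton's identities, for $j\ge1$, the component of $\ch^0(\cE)e^{t\omega}$ in $H^{2j}$ is a
polynomial in $\sigma_1,\dots,\sigma_j$. It is weighted homogeneous of degree $j$, and its
coefficients do not depend on $r$. We multiply by $e^{-t\omega}$. Then $\ch^0_k(\cE)$ is a
universal linear combination of $r(t\omega)^k$ and of the classes
\[
\sigma_{k_1}\cdots\sigma_{k_l}\,(t\omega)^{k-j},\qquad1\le j=k_1+\dots+k_l\le k .
\]
Together with \eqref{eq:segre}, this proves (1).

Assume now that $X=\widetilde X$ is smooth. As $\zeta$ is nef, $\sigma_k$ is a limit of classes
of closed positive forms. The norm of such a class is bounded by a constant times its mass.
Hence $\|\sigma_k\|\le C\,\sigma_k\cdot\omega^{n-k}\le C(rt)^k$. The same expansion gives
$\|\ch_k^0(\cE)\|\le C(rt)^k$.

Finally, put $R=1+\|c_1(\cE)\|/r+rt$. We apply Theorem \ref{thm:nef}(2), with $\alpha$ harmonic
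and $t'=t+1/r$. Then the hypothesis of Proposition \ref{prop:coh} holds with $T\le CR$. Since
$\ch(\cE)=\ch^0(\cE)e^{c_1(\cE)/r}$, we also have $\|\ch_j(\cE)\|\le CrR^j$. Therefore
$h^i(X,\cE)\le CrR^n$, which completes the proof.
\end{proof}

\end{document}
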